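\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\alp{\alpha}\def\bet{\beta}\def\gam{\gamma}\def\del{\delta}
\def\kap{\kappa}\def\lam{\lambda}\def\tet{\theta}\def\eps{\varepsilon}
\def\calB{\mathcal B}\def\calD{\mathcal D}\def\calJ{\mathcal J}
\def\calM{\mathcal M}\def\calP{\mathcal P}\def\calS{\mathcal S}
\def\calU{\mathcal U}\def\calV{\mathcal V}
\def\grA{\mathfrak A}\def\grh{\mathfrak h}
\def\grm{\mathfrak m}\def\grM{\mathfrak M}
\def\le{\leqslant}\def\ge{\geqslant}
\def\d{\,{\rm d}}
\DeclareMathOperator{\mes}{mes}

\begin{document}
\title{Sums of three cubes and large values of Weyl sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that when $X$ is large, at least $X^{0.94808}$ integers up to $X$ are sums of three positive cubes. This improves on Wooley's exponent $0.91709477$. The proof combines a large values form of efficient differencing with a tenth moment estimate for dilates of the differenced exponential sum. The latter replaces Vaughan's minor arc estimate in a range where that estimate is too weak.
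\end{abstract}
\maketitle

\section{Introduction}
It is conjectured that a positive proportion of the natural numbers are sums of three positive cubes. The known approximations to this conjecture rest on upper bounds for sixth moments of cubic Weyl sums. Since 1989 the strongest unconditional bounds have come from Vaughan's iterative method \cite{Vau1989}, and they depend on a pointwise minor arc estimate for a differenced exponential sum. In this paper we apply the iteration to the sets on which a Weyl sum is large. We then show that the multiplicative structure of these sets allows one to go further than the pointwise estimate permits.

Let $N(X)$ count the integers up to $X$ that are sums of three positive cubes, and put
$$\del=\tfrac{19}{137}(\sqrt{17}-3)=0.15575917\ldots .$$

\begin{theorem}\label{t1}
For each $\eps>0$ one has $N(X)\gg X^{1-\del/3-\eps}$. In particular, $N(X)\ge X^{0.94808}$ for all large $X$.
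\end{theorem}

Davenport \cite{Dav1939,Dav1950} obtained such a bound with $13/15$, and later $47/54$, in place of $1-\del/3$. Vaughan \cite{Vau1985,Vau1986,Vau1989} reached $8/9$, $19/21$ and $11/12$. Wooley passed $11/12$ by means of fractional moments \cite{Woo1995,Woo2000}, and in \cite{Woo2015} he arrived at $0.91709477$. The subject is surveyed by Maynard \cite{May2026}. We do not attain the expected bound $N(X)\gg X^{1-\eps}$. This is known only under hypotheses on Hasse-Weil $L$-functions, by work of Hooley \cite{Hoo1997} and Heath-Brown \cite{HB1998}, and Wang \cite{Wan2021} obtains positive density under further conjectures.

We deduce Theorem \ref{t1} from a mean value estimate. As usual, $e(z)=e^{2\pi{\rm i}z}$.

\begin{theorem}\label{t2}
Let $\eps>0$, and let $P$ be large. There is a set $\calB$ of at least $P^{1-\eps}$ natural numbers, each of size $O_\eps(P)$, for which
$$\int_0^1\Bigl|\sum_{1\le x\le P}e(\alp x^3)\Bigr|^2\Bigl|\sum_{y\in\calB}e(\alp y^3)\Bigr|^4\d\alp\ll P^{3+\del+\eps}.$$
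\end{theorem}

The corresponding exponent in \cite[Theorem 1.2]{Woo2015}, where $\calB$ is a set of smooth numbers, is $3.24871567$. The elements of our set have one prime factor of size $P^{8/137}$, and are otherwise smooth.

We now describe the argument. Let $f$ be a cubic Weyl sum of length $P$ whose variable has a factor $m$ of size $M$. If $f$ is large at $\alp$, then a shorter sum is large at points $m^3\alp$. The measures of the two sets of large values are related through a function $W(\bet)$, the normalised mean square of a Weyl sum over all $m$ and $\alp$ with $m^3\alp\equiv\bet\pmod 1$. This function is bounded, apart from a fluctuation of variance about $M^{-4}$. In \S2 we choose $M$ in terms of $V$, and find that $|f|^2>VP$ on a set of measure at most about $V^{-\lam}$, where $\lam=\frac12(1+\sqrt{17})$. Thus there is square root cancellation in all moments up to $2\lam=5.123\ldots$. The idea of iterating adaptively on sets of large values is due to Chow and Dietmann \cite{CD2026}, who use it for large degree. We also follow them in using products of primes, and in the removal of common factors.

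In the sixth moment, the levels $V\le M^\lam$ then cost a factor $M^{2\lam-4}$. For higher levels one must show that $W$ is bounded more often than its variance guarantees. Vaughan's estimate gives roughly $W\ll1+(P/M^7)^{1/2}$ on the minor arcs, which suffices only when $M\ge P^{1/7}$. Most of our work goes into taking $M=P^{19/137}$ instead.

Write $m=m_1u$. It is enough to bound the average of $W(u^3\bet)$ over $u$. In \S3 we express $W(\bet)$ through products $\tet(h\bet)E(h^3\bet)$, where $\tet$ is a quadratic and $E$ a sextic exponential sum. In \S4 we show that, on average over $h$, the arguments $\gam=h\bet$ and $h^2\gam$ may be treated as independent. In \S5 we use Poisson summation to show that the dilates $\tet(u^3\gam)$ behave like independent variables up to the tenth moment. This yields cancellation in the sum over $u$, in addition to the cancellation in $\tet$ and $E$ on which Vaughan's estimate relies. The theorems are proved in \S6.

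Throughout, $n$ is a fixed positive multiple of $137$, and $P$ is large in terms of $n$. Statements involving $\eps$ hold for each $\eps>0$, and implicit constants may depend on $n$ and $\eps$. Integrals without limits and norms $\|\cdot\|_p$ refer to $\mathbb R/\mathbb Z$, unless another measure is indicated. The distance from $\bet$ to the nearest integer is $\|\bet\|$.

\section{Large values of cubic Weyl sums}
We fix the parameters
$$Y=P^{1/n},\quad K=P^{4/137},\quad M=P^{19/137},\quad U=K^2,\quad \lam=\tfrac12(1+\sqrt{17}),$$
and record the relations
\begin{equation}\label{par}
M^4=K^{19},\quad P=KM^7,\quad \lam(\lam-1)=4,\quad P^\del=M^{2\lam-4}=M^{\lam(3-\lam)}.
\end{equation}
Let $I_0=\{0,1,\ldots,129n/137\}$. Let $\calP_0$ be the set of primes $p\equiv5\pmod{12}$ in $(U,2U]$, and for $i\ge1$ let $\calP_i$ be the set of such primes in $(2^iY,2^{i+1}Y]$. Put $Y_0=U$, and $Y_i=Y$ for $i\ge1$. When $I\subseteq I_0$, define
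$$\calD_I=\Bigl\{\prod_{i\in I}p_i:p_i\in\calP_i\Bigr\},\qquad Y_I=\prod_{i\in I}Y_i,\qquad f_I(\alp)=\sum_{x\in\calD_I}e(\alp x^3).$$
Then $Y_{I_0}=P$ and $Y_I^{1-\eps}\ll|\calD_I|\le Y_I$. Each $x\in\calD_I$ is squarefree, has at most $2^n$ divisors, and satisfies $Y_I\le x\ll Y_I$. For $J\subseteq I$ one has
\begin{equation}\label{fac}
f_I(\alp)=\sum_{m\in\calD_J}f_{I\setminus J}(m^3\alp).
\end{equation}
Given a sum $G(\alp)=\sum a_xe(\alp x^3)$, we write $G^{[d]}$ for the subsum with $d\mid x$, and $G^{(m)}$ for that with $(x,m)=1$. Thus $G^{(m)}=\sum_{d|m}\mu(d)G^{[d]}$, and the summand in \eqref{fac} is $f_I^{[m]}(\alp)$.

\begin{lemma}\label{var}
Let $G(\alp)=\sum_{0<|x|\le X}a_xe(\alp x^3)$, where $|a_x|\le1$ and $1\le X\le P^2$. Then for $J\subseteq I_0$ and non-negative $\Psi\in L^2$, one has
$$\frac1{XY_J}\sum_{m\in\calD_J}\int|G^{(m)}(\alp)|^2\Psi(m^3\alp)\d\alp\ll\|\Psi\|_1+P^\eps Y_J^{-2}\|\Psi\|_2.$$
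\end{lemma}

\begin{proof}
Expand the square. A pair $x,y$ contributes only when $l=(x^3-y^3)/m^3$ is an integer, and then it contributes at most $|\widehat\Psi(l)|$. Cubing is injective on the units modulo $m^3$, so $x-y=hm^3$ for some $h$. The terms with $h=0$ give $O(XY_J\|\Psi\|_1)$. There remain $O(X^2Y_J^{-2})$ triples $x,y,m$. For these,
$$4l=h\bigl(3(x+y)^2+(hm^3)^2\bigr)\ne0,$$
so by divisor estimates each $l$ arises $O(P^\eps)$ times. The inequalities of Cauchy and Bessel now give the result.
\end{proof}

Given $J\subseteq I$ and $V>0$, we put
\begin{equation}\label{psi}
\Psi(\bet)=Y_J(VY_I)^{-1/2}|f_{I\setminus J}(\bet)|
\end{equation}
when the right hand side exceeds $\frac14$, and $\Psi(\bet)=0$ otherwise. For any $\calM\subseteq\calD_J$,
\begin{equation}\label{det}
\Bigl|\sum_{m\in\calM}f_{I\setminus J}(m^3\alp)\Bigr|\ge\tfrac12(VY_I)^{1/2}\quad\text{implies}\quad Y_J^{-1}\sum_{m\in\calM}\Psi(m^3\alp)\ge\tfrac14.
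\end{equation}

\begin{lemma}\label{lv}
Suppose that $0\notin I$ and $V>0$. Then
$$\mes\{\alp:|f_I(\alp)|^2>VY_I\}\ll Y^7V^{-\lam}.$$
\end{lemma}

\begin{proof}
We use induction on $|I|$. The bound is trivial when $V<Y^\lam$, since $\lam^2<7$, and also when $V\ge Y_I$. This covers the case $I=\emptyset$. In the remaining cases there is a non-empty $J\subseteq I$ with
\begin{equation}\label{choice}
Y_J^\lam\le V<(YY_J)^\lam.
\end{equation}
The inductive hypothesis for $I\setminus J$, summed over dyadic levels, gives
\begin{equation}\label{psinorm}
\|\Psi\|_1\ll\|\Psi\|_2^2\ll Y^7(Y_J/V)^\lam.
\end{equation}
Since $2/\lam=\frac12(\lam-1)$, it follows from \eqref{choice} that $Y_J^{-2}(Y_J/V)^{\lam/2}\le YV^{1-\lam}$. Hence
\begin{equation}\label{bal}
\|\Psi\|_1+YY_J^{-2}\|\Psi\|_2\ll Y^7V^{1-\lam}.
\end{equation}

Consider the points at which $|f_I^{[d]}|^2>4^{-n-1}VY_I$ for some $d\in\calD_{J'}$ with $\emptyset\ne J'\subseteq J$. By the inductive hypothesis, they have measure
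$$\ll\sum_{J'}Y_{J'}Y^7(VY_{J'})^{-\lam}\ll Y^7V^{-\lam}.$$
Let $S$ consist of the other points with $|f_I|^2>VY_I$. On $S$ we have $|f_I^{(m)}|^2\ge\frac14VY_I$ for all $m\in\calD_J$. Thus \eqref{fac}, \eqref{det} and Lemma \ref{var}, with $\eps=1/n$, show that $V\mes S$ is at most a constant multiple of the left hand side of \eqref{bal}. This completes the induction.
\end{proof}

We note for later use that \eqref{psinorm} now holds whenever $0\notin I\setminus J$, and that \eqref{bal} holds if \eqref{choice} is satisfied as well. Also, Hua's lemma \cite[Lemma 2.5]{Vau1997} gives $\int|f_I|^8\ll Y_I^{5+\eps}$, so the measure in Lemma \ref{lv} is $O(P^{1+\eps}V^{-4})$. We use this bound when $V^{4-\lam}>P$, and Lemma \ref{lv} otherwise. As $(3-\lam)/(4-\lam)<0.31$, we obtain
\begin{equation}\label{six}
\int|f_I(\alp)|^6\d\alp\ll P^{0.31}Y^7Y_I^3\qquad(0\notin I).
\end{equation}

\section{The differenced exponential sum}
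The unrestricted variable will carry a Gaussian weight. Put
$$F(\alp)=\sum_{0<|x|\le P\log P}\exp\bigl(-\pi x^2/(2P^2)\bigr)e(\alp x^3),$$
and for non-empty $J\subseteq I_0$ define
$$W_J(\bet)=\frac1{PY_J}\sum_{m\in\calD_J}m^{-3}\sum_{a=1}^{m^3}\Bigl|F^{(m)}\Bigl(\frac{\bet+a}{m^3}\Bigr)\Bigr|^2.$$
A change of variable and Lemma \ref{var} show that, for non-negative $\Phi\in L^2$,
\begin{equation}\label{push}
\frac1{PY_J}\sum_{m\in\calD_J}\int|F^{(m)}(\alp)|^2\Phi(m^3\alp)\d\alp=\int W_J\Phi\ll P^\eps\bigl(\|\Phi\|_1+Y_J^{-2}\|\Phi\|_2\bigr).
\end{equation}

Let $\nu$ be the complex measure $(4\pi{\rm i})^{-1}\Gamma(s/2)\pi^{-s/2}P^s\d s$ on the line $\operatorname{Re}s=1/\log P$. Its total variation is $O(\log P)$, and $\exp(-\pi t^2/P^2)=\int t^{-s}\d\nu(s)$ for $t>0$. Define
$$\tet(\gam)=P^{-1/2}\sum_{z\in\mathbb Z}\exp(-\pi z^2/P^2)e(6\gam z^2),\qquad E(\kap)=Y_J^{-1/2}\sum_{m\in\calD_J}m^{-3s}e(2\kap m^6).$$
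We suppress the dependence of $E$ on $J$ and $s$. All our estimates are uniform in $s$.

\begin{lemma}\label{exp}
Suppose that $l\le P$ is a natural number and $lHY_J^3\ge P\log P$. Then
$$W_J(\bet)\le\frac{4l}{(PY_J)^{1/2}}\operatorname{Re}\int\sum_{1\le h\le H}(lh)^{-s}\tet(lh\bet)E(l^3h^3\bet)\d\nu(s)+O(l).$$
\end{lemma}

\begin{proof}
By orthogonality, the mean over $a$ in the definition of $W_J$ is the sum, over reduced classes $r$ modulo $m^3$, of the squared modulus of the part of $F(\bet/m^3)$ with $x\equiv r$. We drop the condition $|x|\le P\log P$ with negligible error. Next we split each class into $2l$ classes modulo $2lm^3$, apply Cauchy's inequality, and add the missing classes by positivity. This leaves $2l$ times a sum over all pairs $x=z+lhm^3$, $y=z-lhm^3$, with $z,h\in\mathbb Z$. That sum is
$$P^{1/2}\sum_{h\in\mathbb Z}\exp\bigl(-\pi(lhm^3/P)^2\bigr)\tet(lh\bet)e(2l^3h^3m^6\bet).$$
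The term $h=0$ is $O(P)$, the terms with $|h|>H$ are negligible, and the terms $\pm h$ are conjugate. It remains to express the weight by means of $\nu$, and to sum over $m$.
\end{proof}

Weyl differencing shows that $|\tet(\gam)|^2\ll\Theta(\gam)$, where
$$\Theta(\gam)=P^{-1}\sum_{|l|\le2P\log P}\min\{P,\|6l\gam\|^{-1}\}\ge1.$$
We measure the quality of rational approximation by
$$\grh(\bet;X)=\min_{q\in\mathbb N}(q+X\|q\bet\|),\qquad\grh_J(\bet)=\grh(\bet;P^3Y_J^{-3}).$$
The next lemma is a variant of \cite[Lemmata 3.1 and 3.4]{Vau1989}.

\begin{lemma}\label{ms}
Suppose that $1<Y_J\le M$ and $PY_J^{-3}\le H\le2PY_J^{-3}\log P$. Then
$$\sum_{1\le h\le H}\Theta(h\bet)\ll P^\eps H\bigl(1+P/\grh_J(\bet)\bigr).$$
If $\grh_J(\bet)\ge Y_J^4$, then also $\sum_{1\le h\le H}|E(h^3\bet)|^2\ll P^\eps H$.
\end{lemma}

\begin{proof}
With $L=12HP\log P$, the first sum is
$$\ll H+P^{\eps-1}\sum_{1\le l\le L}\min\{P,\|l\bet\|^{-1}\}.$$
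Let $1/P\le\Delta\le1$. The lattice of points $(l/L,(l\bet-a)/\Delta)$, with $l,a\in\mathbb Z$, has determinant $1/(L\Delta)\le1$. Its non-zero vectors have length $\gg\min\{1,\grh_J(\bet)/(LP\Delta)\}$. Hence $\|l\bet\|\le\Delta$ for $O(L\Delta(1+P/\grh_J(\bet)))$ values of $l\le L$. A dyadic summation gives the first claim.

For the second, write $Z=Y_J$, so that $H\ge KZ^4$. We use the standard estimate
$$\sum_{1\le h\le H}e(\xi h^3)\ll H^{1+\eps}\bigl(H^{-1/4}+\grh(\xi;H^3)^{-1/3}\bigr),$$
which follows from \cite[Lemma 2.4 and Theorems 4.1 and 4.2]{Vau1997}. Given $m>m'$ in $\calD_J$, put $k=2(m^6-m'^6)$. On expanding $|E|^2$, we see that it suffices to prove that
\begin{equation}\label{pairs}
\sum\grh(k\bet;H^3)^{-1/3}\ll P^\eps Z,
\end{equation}
where the sum is over the pairs with $\grh(k\bet;H^3)\le Z^3$. For such a pair, write $\grh(k\bet;H^3)=r+H^3|rk\bet-b|$. Since $rk\ll Z^9$ and $Z^{12}=o(H^3)$, all the fractions $b/(rk)$ coincide. Let their value be $a/q$ in lowest terms. Then $r\ge q/(q,k)$ and $k\ge Z^5$, whence
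\begin{equation}\label{low}
(q,k)\,\grh(k\bet;H^3)\ge q+H^3Z^5|q\bet-a|\ge\max\{q,\grh_J(\bet)/Z\}\ge\max\{q,Z^3\}.
\end{equation}

Let $d\mid q$, and suppose that $d\mid m^6-m'^6$. Then $g=(m,d)$ divides $m'$, and $m/g$ is coprime to $d$. Given $m$, the integer $m'/g$ therefore lies in $O(P^\eps)$ classes modulo $d_1=d/(d,g^6)$. Since $g^2d_1\ge d^{1/3}$, the number of such pairs is
$$\ll P^\eps\sum_{g\mid d}\frac Zg\Bigl(\frac Z{gd_1}+1\Bigr)\ll P^{2\eps}(Z^2d^{-1/3}+Z).$$
Thus $\sum(q,k)^{1/3}\ll P^\eps(Z^2+Zq^{1/3})$, and \eqref{pairs} follows from \eqref{low}.
\end{proof}

Let $\grM$ be the set of $\bet$ with $\grh(\bet;P^3M^{-3})\le P$, and let $\grm$ be its complement.

\begin{lemma}\label{arcs}
Suppose that $Y_J=M$. Then $W_J(\bet)\ll P^\eps K^{1/2}$ for $\bet\in\grm$. Moreover, when $0\notin I$ and $Y_I\le P/M$, one has
$$\int_\grM W_J(\bet)|f_I(\bet)|^4\d\bet\ll P^\del Y^4M^{-2}Y_I^2.$$
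\end{lemma}

\begin{proof}
Apply Lemma \ref{exp} with $l=1$, followed by Cauchy's inequality and Lemma \ref{ms}. When $\grh_J(\bet)\ge M^4$, this gives
$$W_J(\bet)^2\ll P^\eps K\bigl(1+P/\grh_J(\bet)\bigr),$$
and the first claim follows. Since $|E|^2\le M$, the same bound holds for all $\bet$ with an extra factor $M$.

Next we argue as in \cite[Lemma 2]{Bru1988}. Let $X\le P$. Write $\bet=a/q+\xi$, sum over all $a$ modulo $q$, and integrate over $\xi$. This shows that
\begin{align*}
\int_{\grh_J\le X}\frac{|f_I(\bet)|^2}{\grh_J(\bet)}\d\bet&\ll P^{\eps-3}M^3\sum_{q\le X}\#\{x,y\in\calD_I:q\mid x^3-y^3\}\\
&\ll P^{2\eps-3}M^3Y_I(X+Y_I).
\end{align*}
Taking $X=P$ and $X=M^4$, we deduce that
$$\int_\grM W_J^2|f_I|^2\ll P^{\eps-2}KM^3Y_I\bigl(P+M(M^4+Y_I)\bigr)\ll P^\eps M^{-4}Y_I.$$
The second claim follows from \eqref{six} and Cauchy's inequality, because $\del>0.155$.
\end{proof}

\section{Separating the two frequencies}
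We call a function on $\mathbb R/\mathbb Z$ \emph{tame} if its supremum and its Lipschitz constant are bounded by a fixed power of $P$. The functions $\tet$, $\Theta$ and $E$ are tame. Tameness is preserved by products, absolute values, maxima and minima, by sums and dilations of polynomial size, and by taking real powers of functions bounded below by $1$. We start with a familiar orthogonality principle.

\begin{lemma}\label{orth}
Let $k\in\{1,2\}$ and $H\le P^2$, and let $\phi_h$ $(1\le h\le H)$ be tame. Then
$$\int\Bigl|\sum_{h\le H}\Bigl(\phi_h(h^k\gam)-\int\phi_h\Bigr)\Bigr|^2\d\gam\ll P^\eps\sum_{h\le H}\|\phi_h\|_2^2+P^{-10}.$$
\end{lemma}

\begin{proof}
Truncate each Fourier series at a sufficiently large fixed power of $P$. By tameness the error is acceptable. A non-zero frequency $lh^k$ then arises from $O(P^\eps)$ values of $h$, so the result follows from Parseval's identity and Cauchy's inequality.
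\end{proof}

We write $\mathbb E_h$ for the mean over $1\le h\le H$, and draw two consequences. First, suppose that $\mathbb E_h\|\phi_h\|_2^2\ll P^\eps$. Then there is a function $G\ge0$ with
\begin{equation}\label{conc}
|\mathbb E_h\phi_h(h\bet)|\ll P^\eps+G(\bet)\quad\text{and}\quad\int G^2\ll P^\eps H^{-1}.
\end{equation}
Second, when $\phi\in L^2$ and $\psi$ is tame, one has
\begin{equation}\label{mix}
\mathbb E_h\int\phi(\gam)\psi(h^2\gam)\d\gam-\int\phi\int\psi\ll P^\eps H^{-1/2}\|\phi\|_2(\|\psi\|_2+P^{-5}).
\end{equation}

We shall also need the estimates
\begin{equation}\label{four}
\int\Theta^2\ll P^\eps\quad\text{and}\quad\int\Bigl|\sum_{1\le v\le P}b_vE(v^3\kap)\Bigr|^4\d\kap\ll P^\eps\Bigl(\sum|b_v|^2\Bigr)^2.
\end{equation}
The first follows from Lemma \ref{orth}, applied to $\min\{P,\|6\gam\|^{-1}\}$. The second holds because an integer of polynomial size has $O(P^\eps)$ representations in the form $(v_1m_1^2)^3+(v_2m_2^2)^3$.

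Now let $\calV$ be a set of integers in $(R,2R]$, and put
\begin{equation}\label{B}
B(\kap)^2=1+R^{-1}\sum_{v\in\calV}|E(v^3\kap)|^2.
\end{equation}
Suppose that $a_v$ $(v\in\calV)$ and $A\ge1$ are measurable functions satisfying
$$R^{-1}\sum_{v\in\calV}|a_v(\gam)|^2\ll A(\gam)^2\quad\text{and}\quad\int A^4\ll P^\eps.$$
For $j\in\{2,5\}$ and $\calS\subseteq\calV^j$, define
\begin{equation}\label{Om}
\Omega(\gam,\kap)=R^{-j/2}\bigl(A(\gam)B(\kap)\bigr)^{1-j}\Bigl|\sum_{\mathbf v\in\calS}\prod_{i=1}^ja_{v_i}(\gam)E(v_i^3\kap)\Bigr|.
\end{equation}

\begin{lemma}\label{sep}
If $1\le R^{2j}\le H\le P$, then
$$\mathbb E_h\int\Omega(\gam,h^2\gam)^2\d\gam\le\iint\Omega(\gam,\kap)^2\d\gam\d\kap+O(P^\eps).$$
\end{lemma}

\begin{proof}
We have $\Omega^2=R^j\sum_{\mathbf v,\mathbf w\in\calS}\phi_{\mathbf v,\mathbf w}(\gam)\psi_{\mathbf v,\mathbf w}(\kap)$, where
$$\phi_{\mathbf v,\mathbf w}=R^{-j}A^{2-2j}\prod_ia_{v_i}\overline{a_{w_i}},\qquad\psi_{\mathbf v,\mathbf w}=R^{-j}B^{2-2j}\prod_iE(v_i^3\kap)\overline{E(w_i^3\kap)}.$$
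Here $\sum|\phi_{\mathbf v,\mathbf w}|^2\ll A^4$ and $\sum|\psi_{\mathbf v,\mathbf w}|^2\le B^4$. Moreover $\int B^4\ll P^\eps$, by \eqref{four}. Apply \eqref{mix} to each of the $O(P)$ terms. By Cauchy's inequality the total error is $O(P^\eps R^jH^{-1/2})$.
\end{proof}

\section{Two auxiliary mean value estimates}
In this section $J=J_1\cup\{0\}$, where $0\notin J_1$ and $Y_{J_1}=M_1=M/U$. Thus $Y_J=M$. Let $\grm_1$ be the set of $\bet$ with $\grh_{J_1}(\bet)>P/8$.

Our first estimate is obtained by averaging Lemma \ref{exp} over $l$. This way of giving a difference a factor of prescribed size is used by Ding, Li, Liu, Sun and Zhao \cite[\S4]{DLLSZ}.

\begin{lemma}\label{fourth}
There is a function $G_1\ge0$ with $\int G_1^4\ll P^\eps K^{-21}$ such that
$$W_{J_1}(\bet)\ll P^\eps K^5\bigl(1+G_1(\bet)\bigr)\qquad(\bet\in\grm_1).$$
\end{lemma}

\begin{proof}
Here $E$ is formed with $J_1$. Take $R=K^5$ and $H=K^{21}\log P$, so that $RHM_1^3=P\log P$. Let $\calV$ contain all the integers in $(R,2R]$, and put
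$$a_v(\gam)=R^{-1}v^{1-s}\tet(v\gam),\qquad A(\gam)^2=1+R^{-1}\sum_{v\in\calV}\Theta(v\gam),$$
$$Z(\gam,\kap)=R^{-1/2}\sum_{v\in\calV}a_v(\gam)E(v^3\kap).$$
Since $HR^{1/2}(PM_1)^{-1/2}=K^5\log P$, the mean of Lemma \ref{exp} over $l\in\calV$ is
\begin{equation}\label{avl}
W_{J_1}(\bet)\ll P^\eps K^5\Bigl(1+\int\mathbb E_h|Z(h\bet,h^3\bet)|\,|{\rm d}\nu|\Bigr).
\end{equation}

The function $\Omega=|Z|^2/(AB)$ has the form \eqref{Om} with $j=2$. By \eqref{four}, one has $\int|Z|^4\d\kap\ll P^\eps A(\gam)^4$, and hence $\iint\Omega^2\ll P^\eps$. Lemma \ref{sep} and \eqref{conc} therefore give
$$\mathbb E_h\Omega(h\bet,h^3\bet)\ll P^\eps+G(\bet),\qquad\int G^2\ll P^\eps K^{-21}.$$
When $\bet\in\grm_1$, we apply Lemma \ref{ms} with $2RH$ in place of $H$. With a divisor estimate, it shows that $\mathbb E_hA(h\bet)B(h^3\bet)\ll P^\eps$. By Cauchy's inequality, therefore,
$$\mathbb E_h|Z(h\bet,h^3\bet)|\ll P^\eps\bigl(1+G(\bet)^{1/2}\bigr).$$
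Take $G_1=\int G^{1/2}|{\rm d}\nu|$. The lemma follows from \eqref{avl} and Minkowski's inequality.
\end{proof}

For the rest of the section $E$ is formed with $J$, and $H=PM^{-3}\log P=U^{10}\log P$. Let $\calU$ be a non-empty subset of $\calP_0$. Define $B$ by \eqref{B} with $R=U$ and $\calV=\calU$, and put
$$A(\gam)^2=|\calU|^{-1}\sum_{u\in\calU}\Theta(u^3\gam),\qquad Z(\gam,\kap)=U^{-1/2}\sum_{u\in\calU}\tet(u^3\gam)E(u^3\kap),$$
$$\sigma(\gam,\kap)^2=U^{-1}\sum_{u\in\calU}|\tet(u^3\gam)E(u^3\kap)|^2.$$
The next lemma expresses square root cancellation in $Z$, in the tenth moment.

\begin{lemma}\label{tenth}
There is a constant $C_0$ such that the function
$$\Omega^*=(AB)^{-4}\max\{0,|Z|-C_0\sigma-C_0AB\}^5$$
satisfies $\mathbb E_h\int\Omega^*(\gam,h^2\gam)^2\d\gam\ll P^\eps$, uniformly in $\calU$.
\end{lemma}

\begin{proof}
We begin by decomposing $\tet(u^3\gam)$. Put $Q=PU^{3/2}$. By Dirichlet's theorem we may write $6\gam=a/q+\xi$, with $(a,q)=1$, $q\le Q$ and $|\xi|\le1/(qQ)$. We take $q$ minimal. Let
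$$\Lambda=1+U^3P^2|\xi|,\qquad C=q\Lambda/P\le2U^{3/2},\qquad\zeta_u=1-2{\rm i}u^3P^2\xi.$$
The terms $l=qt$ with $0\le t\le1/C$ show that $\Theta(u^3\gam)\gg1/C$, and so $A^2\gg1/C$.

Write $S(q,b,c)=\sum_{z=1}^qe((bz^2+cz)/q)$. By Poisson summation,
$$\tet(u^3\gam)=\frac{P^{1/2}}{q\zeta_u^{1/2}}\sum_{c\in\mathbb Z}S(q,au^3,c)\exp\Bigl(-\frac{\pi c^2P^2}{q^2\zeta_u}\Bigr).$$
Suppose that $u\nmid q$. Then $|S(q,au^3,c)|\le(2q)^{1/2}$, so the term indexed by $c$ is
$$\ll C^{-1/2}\exp\bigl(-c^2/(100C^2)\bigr).$$
Let $\tet_u^0$ be the term $c=0$, and let $\tet_u^1$ be the sum of the terms with $0<|c|\le C\log P$. Then $\tet(u^3\gam)=\tet_u^0+\tet_u^1+O(1/P)$ and $\tet_u^0\ll A$. For the $O(1)$ primes $u\in\calU$ dividing $q$, we put $\tet_u^0=\tet_u^1=0$. These primes contribute $O(\sigma)$ to $Z$.

For any complex numbers $y_u$, Newton's identities show that
$$\Bigl|\sum y_u\Bigr|\ll\Bigl(\sum|y_u|^2\Bigr)^{1/2}+\Bigl|\sum_{u_1<\cdots<u_5}y_{u_1}\cdots y_{u_5}\Bigr|^{1/5}.$$
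We apply this with $y_u=U^{-1/2}\tet_u^1E(u^3\kap)$, for which the first term on the right is $O(\sigma+AB)$. It follows that $\Omega^*\ll\Omega_0+\Omega_1$ when $C_0$ is large enough. Here $\Omega_0$ is the function \eqref{Om} with $j=5$, $a_u=\tet_u^0$ and $\calS=\calU^5$, and $\Omega_1$ is that with $a_u=\tet_u^1$ and $\calS$ the set of increasing quintuples.

Since $U^{10}\le H$, Lemma \ref{sep} reduces our task to showing that $\iint\Omega_i^2\ll P^\eps$ for $i=0,1$. Fix $\kap$, and put $b_u=U^{-1/2}E(u^3\kap)/B(\kap)$, so that $\sum|b_u|^2\le1$. As $\int B^2\ll1$, it is enough to prove that
\begin{equation}\label{goal}
\int A^{-8}\Bigl|\sum_ub_u\tet_u^0\Bigr|^{10}\d\gam\ll P^\eps\quad\text{and}\quad\int\Bigl|\sum_{u_1<\cdots<u_5}\prod_{i=1}^5b_{u_i}\tet_{u_i}^1\Bigr|^2\d\gam\ll P^\eps.
\end{equation}
In both cases we majorise the integral by a sum over $q$ and $a$, and an integral over $\xi$.

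Since $u\equiv1\pmod4$, the evaluation of the Gauss sum gives $S(q,au^3,0)=(\frac qu)S(q,a,0)$ for $u\nmid q$. The first integrand in \eqref{goal} is therefore
$$\ll C^{-1}\Bigl|\sum_ub_u'\Bigl(\frac qu\Bigr)\Bigr|^{10},$$
where $b_u'=b_u(\Lambda/\zeta_u)^{1/2}\ll|b_u|$ is independent of $q$ and $a$. Summing over $a$ replaces $C^{-1}$ by at most $P/\Lambda$. Now expand the tenth power and sum over $q\le Q$. The tuples whose product is a square contribute $O(Q)$. Any other tuple gives a non-principal character of modulus $O(U^{10})$, so these together contribute $O(U^{10}(\sum|b_u|)^{10})=O(U^{15})$. This too is $O(Q)$. Since $\int_{-1}^1\Lambda^{-1}\d\xi\ll P^{\eps-2}U^{-3}$, the first bound in \eqref{goal} follows.

For the second, fix $q$ and $\xi$, and divide the reduced residues $a$ into $O(P^\eps)$ classes modulo squares. In the class of $a_0$, write $a\equiv a_0\overline t^{\,2}$ with $t$ odd, where a bar denotes inversion modulo $q$. Put $y=(t^2-1)/4$. Distinct $a$ in the class give distinct $y$ modulo $q$. A dilation and a translation of the variable of summation show that
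$$S(q,au^3,c)=S(q,a_0u^3,ct)=e\bigl(-\overline{a_0u^3}c^2y/q\bigr)S(q,a_0u^3,c).$$
Extend the sum to all $y$ modulo $q$. By orthogonality, the sum over $a$ of the second integrand is
\begin{equation}\label{cong}
\ll P^\eps qC^{-5}\sum\prod_{i=1}^5|b_{u_i}b_{v_i}|.
\end{equation}
This sum is over increasing quintuples $\mathbf u,\mathbf v$, and integers with $0<|c_i|,|d_i|\le C\log P$, for which $q$ divides the integer
$$\Delta=\Bigl(\prod_{i=1}^5u_iv_i\Bigr)^3\sum_{i=1}^5\Bigl(\frac{c_i^2}{u_i^3}-\frac{d_i^2}{v_i^3}\Bigr).$$

Suppose that $\Delta=0$. We have $0<|c_i|,|d_i|<\frac12U^2$, so $u_i^3\nmid c_i^2$. Hence each $u_i$ occurs in $\mathbf v$, and $\mathbf u=\mathbf v$. Then $c_i^2\equiv d_i^2\pmod{u_i^3}$, which forces $c_i\equiv\pm d_i\pmod{u_i^2}$, and so $c_i=\pm d_i$. These terms contribute $O(P^\eps q)$ to \eqref{cong}. As $\xi$ ranges over an interval of length $2/(qQ)$, they contribute $O(P^\eps)$ to the integral.

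A non-zero $\Delta$ has $O(P^\eps)$ divisors $q$. The part of the integral with $\Delta\ne0$ and $C_1<C\le2C_1$ is therefore
$$\ll P^\eps Q^{-1}C_1^5\Bigl(\sum|b_u|\Bigr)^{10}\ll P^\eps Q^{-1}U^{25/2}\ll P^\eps.$$
Summing over dyadic values of $C_1$ completes the proof of \eqref{goal}.
\end{proof}

\begin{lemma}\label{dil}
There are functions $G_2,G_3\ge0$, with
$$\int G_2^{10}\ll P^\eps K^{-25}\quad\text{and}\quad\int G_3^2\ll P^\eps K^{-22},$$
having the following property. Suppose that $\calV$ contains all but $O(1)$ of the primes of $\calP_0$, and that $\grh_J(u^3\bet)>P/8$ for every $u\in\calV\subseteq\calP_0$. Then
$$U^{-1}\sum_{u\in\calV}W_J(u^3\bet)\ll P^\eps\Bigl(1+G_2(\bet)+U^{-1}\sum_{u\in\calV}G_3(u^3\bet)\Bigr).$$
\end{lemma}

\begin{proof}
First fix a non-empty $\calU\subseteq\calP_0$. Since $H(PMU)^{-1/2}=K^{-1/2}\log P$, Lemma \ref{exp} with $l=1$ gives
\begin{equation}\label{avu}
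U^{-1}\sum_{u\in\calU}W_J(u^3\bet)\ll1+P^\eps K^{-1/2}\int\mathbb E_h|Z(h\bet,h^3\bet)|\,|{\rm d}\nu|.
\end{equation}
If $\calU\subseteq\calV$, then $\mathbb E_hA(h\bet)B(h^3\bet)\ll P^\eps$ by Lemma \ref{ms}. Also
$$|Z|\ll\sigma+AB+(AB)^{4/5}(\Omega^*)^{1/5}.$$
H\"older's inequality, Lemma \ref{tenth} and \eqref{conc} thus show that
\begin{equation}\label{Zb}
\mathbb E_h|Z(h\bet,h^3\bet)|\ll P^\eps\bigl(1+G_\calU(\bet)^{1/5}\bigr)+\mathbb E_h\sigma(h\bet,h^3\bet),
\end{equation}
where $G_\calU$ does not depend on $\calV$, and $\int G_\calU^2\ll P^\eps K^{-20}$.

To estimate the last term, put $t_1=\Theta(\gam)$, $t_2=1+|E(\kap)|^2$ and
$$\phi(\gam,\kap)=\min\{t_1t_2,\,U(t_1t_2)^{1/2}\}.$$
Then $\phi^2\le\prod_{i=1}^2t_i\min\{t_i,U^2\}$. By \eqref{four}, each of the two factors has $L^1$ norm $O(P^\eps)$ and $L^2$ norm $O(P^\eps U^2)$. Since $U^8\le H$, it follows from \eqref{mix} that $\mathbb E_h\int\phi(\gam,h^2\gam)^2\d\gam\ll P^\eps$. Hence \eqref{conc} supplies a function $G$, independent of $\calU$, with
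$$\mathbb E_h\phi(h\bet,h^3\bet)\ll P^\eps+G(\bet),\qquad\int G^2\ll P^\eps K^{-20}.$$
Write $\Sigma=U^{-1}\sum_{u\in\calU}\phi(u^3\gam,u^3\kap)$. We separate the terms of $\sigma^2$ according to which expression attains the minimum defining $\phi$. This gives
$$\sigma\ll\Sigma^{1/2}+U^{-1/2}\Sigma\ll K^{1/2}+K^{-1/2}\Sigma.$$
On combining this with \eqref{avu} and \eqref{Zb}, we find that whenever $\calU\subseteq\calV$,
$$U^{-1}\sum_{u\in\calU}W_J(u^3\bet)\ll P^\eps\Bigl(1+K^{-1/2}\int G_\calU(\bet)^{1/5}|{\rm d}\nu|+U^{-1}\sum_{u\in\calV}G_3(u^3\bet)\Bigr),$$
where $G_3=K^{-1}\int G\,|{\rm d}\nu|$.

Finally, choose $\calU$ uniformly at random among the subsets of $\calP_0$, and put $G_\emptyset=0$. For each $u\in\calV$, the event $u\in\calU\subseteq\calV$ has probability $\gg1$. The required inequality therefore holds with $G_2$ equal to the mean over $\calU$ of $K^{-1/2}\int G_\calU^{1/5}|{\rm d}\nu|$. Minkowski's inequality gives the stated bounds for $G_2$ and $G_3$.
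\end{proof}

\section{The sixth moment}
For $I\subseteq I_0$, put
$$\calJ(I)=\int|F(\alp)^2f_I(\alp)^4|\d\alp.$$
We first remove the points at which common factors of the variables dominate. Let $\calD$ be the union of the sets $\calD_J$ with $\emptyset\ne J\subseteq I$. We call $d\in\calD$ \emph{heavy} at $\alp$ if $|F^{[d]}(\alp)|>2^{-n-1}|F(\alp)|$. We call $m\in\calD$ \emph{light} if it has no heavy divisor. Then
\begin{equation}\label{light}
|F(\alp)|\le2|F^{(m)}(\alp)|\qquad\text{for light $m$.}
\end{equation}
Let $b_0$ be a constant, sufficiently large in terms of $n$. Define $\grA$ to be the set of $\alp$ at which there are fewer than $b_0$ heavy numbers, and at which $|f_I^{[d']}(\alp)|\le2^{-b_0-1}|f_I(\alp)|$ for every $d'\in\calD$ having a heavy divisor. For $\alp\in\grA$ and $\emptyset\ne J\subseteq I$, inclusion and exclusion over the heavy divisors of $m$ gives
\begin{equation}\label{lsum}
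\Bigl|\sum_{\substack{m\in\calD_J\\ m\text{ light}}}f_{I\setminus J}(m^3\alp)\Bigr|\ge\tfrac12|f_I(\alp)|.
\end{equation}

\begin{lemma}\label{red}
One has
$$\calJ(I)\ll\int_\grA|F^2f_I^4|+\sum_{\emptyset\ne J\subseteq I}Y_J\calJ(I\setminus J).$$
\end{lemma}

\begin{proof}
All the complete integrals below count solutions of equations with non-negative weights. Each integer occurring in $F$ or $f_I$ has $O(1)$ divisors in $\calD$. The points with at least $b_0$ heavy numbers therefore contribute at most
$$4^{n+1}b_0^{-1}\sum_{d\in\calD}\int|F^{[d]}|^2|f_I|^4\le\tfrac12\calJ(I).$$
The other points outside $\grA$ contribute
$$\ll\sum_{\substack{d,d'\in\calD\\ d\mid d'}}\int|F^{[d]}|^2|f_I^{[d']}|^4\ll\sum_{d\in\calD}\int|F^{[d]}|^2|f_I^{[d]}|^4.$$
When $d\in\calD_J$, divide all six variables by $d$. This does not decrease the Gaussian weights, so the last integral is at most $\calJ(I\setminus J)$.
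\end{proof}

Put $\varpi_I=1$ when $0\in I$, and $\varpi_I=U$ otherwise.

\begin{lemma}\label{level}
Let $V\ge P^\del$, and let $S$ be the set of $\alp\in\grA$ with $|f_I(\alp)|^2>VY_I$. Then
$$\int_S|F(\alp)|^2\d\alp\ll\varpi_IY^7P^{1+\del+\eps}V^{-2}.$$
\end{lemma}

\begin{proof}
We may suppose that $V<Y_I$. We shall choose a non-empty $J\subseteq I$ with $0\notin I\setminus J$, and define $\Psi$ as in \eqref{psi}. Then \eqref{det} and \eqref{lsum} give
\begin{equation}\label{key}
Y_J^{-1}\sum_{\substack{m\in\calD_J\\ m\text{ light}}}\Psi(m^3\alp)\ge\tfrac14\qquad(\alp\in S).
\end{equation}

Suppose first that $V\le M^\lam$. Since $U^\lam<P^{0.15}<V$, we can choose $J$ to satisfy \eqref{choice}. By \eqref{key}, \eqref{light}, \eqref{push} and \eqref{bal},
$$\int_S|F|^2\ll P\int W_J\Psi\ll Y^7P^{1+\eps}V^{1-\lam}.$$
This suffices, because $V^{3-\lam}\le P^\del$ by \eqref{par}.

Suppose next that $V=M^\lam T$ with $T>1$. Choose $J$ with $Y_J=M$, and put $L=T^{\lam-2}$. By \eqref{par} and \eqref{psinorm}, and since $\lam>\frac52$, we have
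\begin{equation}\label{target}
L\|\Psi\|_2^2\ll Y^7P^\del V^{-2}\quad\text{and}\quad P^\del V^{-2}=K^{-19}T^{-2}\ge K^{-19}L^{-4}.
\end{equation}

Let $S_0$ be the part of $S$ on which the terms with $m^3\alp\in\grM$ contribute at least $\frac18$ to \eqref{key}. By H\"older's inequality, \eqref{light}, \eqref{push} and Lemma \ref{arcs},
$$\int_{S_0}|F|^2\ll P\int_\grM W_J\Psi^4\ll Y^4P^{1+\del}V^{-2}.$$
On $S\setminus S_0$ we have
\begin{equation}\label{star}
M^{-1}\sideset{}{^*}\sum_m\Psi(m^3\alp)\ge\tfrac18,
\end{equation}
where the star restricts the sum to light $m\in\calD_J$ with $m^3\alp\in\grm$. Lemma \ref{arcs} then gives
$$\int_{S\setminus S_0}|F|^2\ll P^{1+\eps}K^{1/2}\|\Psi\|_2^2.$$
By \eqref{target}, this is acceptable if $L\ge K^{1/2}$ or $0\notin I$. We may therefore assume that $1\le L<K^{1/2}$, and that $J=J_1\cup\{0\}$ is as in \S5.

We now verify the hypothesis of Lemma \ref{dil}. Suppose that $m_1\in\calD_{J_1}$ divides some $m$ occurring in \eqref{star}, and put $\bet=m_1^3\alp$. Then $m_1$ is light. Also $\bet\in\grm_1$, because $\grh_J(u^3\bet)\le8\grh_{J_1}(\bet)$ for $u\in\calP_0$. Consider the primes $u\in\calP_0$ with $\grh_J(u^3\bet)\le P/8$. For each there are integers $r\ge1$ and $b$ with
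$$r+P^3M^{-3}|ru^3\bet-b|\le P/8.$$
Since $U^3M^3<P$, the fractions $b/(ru^3)$ all have the same value, say $a/q$ in lowest terms. If $u\nmid q$, then $q\mid r$, and so $\grh_{J_1}(\bet)\le P/8$, which is false. Thus all these primes divide $q$. As $q\le PU^3<U^{21}$, there are at most $20$ of them. In addition, $m_1u$ fails to be light for fewer than $b_0$ primes $u\in\calP_0$.

We apply Lemma \ref{dil} to the remaining primes, and sum over $m_1$. This yields
$$M^{-1}\sideset{}{^*}\sum_m\bigl(1+W_J(m^3\alp)\bigr)\ll P^\eps\bigl(1+\Xi(\alp)\bigr),$$
where
$$\Xi(\alp)=M_1^{-1}\sum_{\substack{m_1\in\calD_{J_1}\text{ light}\\ m_1^3\alp\in\grm_1}}G_2(m_1^3\alp)+M^{-1}\sum_{m\in\calD_J\text{ light}}G_3(m^3\alp).$$
Divide $S\setminus S_0$ into the set $S_1$ where $\Xi\le3L$, and the set $S_2$ where $\Xi>3L$.

On $S_1$, Cauchy's inequality and \eqref{star} give
$$1\ll P^\eps LM^{-1}\sideset{}{^*}\sum_m\frac{\Psi(m^3\alp)^2}{1+W_J(m^3\alp)}.$$
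Hence, by \eqref{light}, \eqref{push} and \eqref{target},
$$\int_{S_1}|F|^2\ll P^{1+\eps}L\int\frac{W_J\Psi^2}{1+W_J}\ll Y^7P^{1+\del+\eps}V^{-2}.$$

For $i=2,3$, let $G_i'$ equal $G_i$ where $G_i>L$, and vanish elsewhere. Replacing both $G_i$ by $G_i'$ lowers $\Xi$ by at most $2L$. Thus \eqref{light} and \eqref{push} show that
$$\int_{S_2}|F|^2\ll PL^{-1}\Bigl(\int_{\grm_1}W_{J_1}G_2'+\int W_JG_3'\Bigr).$$
By Lemmata \ref{fourth} and \ref{dil}, together with H\"older's inequality,
\begin{align*}
L^{-1}\int_{\grm_1}W_{J_1}G_2'&\ll P^\eps K^5L^{-1}\bigl(\|G_2'\|_1+\|G_1\|_4\|G_2'\|_{4/3}\bigr)\\
&\ll P^{2\eps}K^5\bigl(K^{-25}L^{-10}+K^{-21/4}(K^{-25}L^{-10})^{3/4}\bigr)\\
&\ll P^{2\eps}K^{-19}L^{-4}.
\end{align*}
Meanwhile, since $L<K^{1/2}$, it follows from \eqref{push} that
$$L^{-1}\int W_JG_3'\ll P^\eps L^{-1}\bigl(\|G_3\|_2^2+M^{-2}\|G_3\|_2\bigr)\ll P^{2\eps}K^{-41/2}L^{-1}\le P^{2\eps}K^{-19}L^{-4}.$$
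By \eqref{target}, the contribution of $S_2$ is also acceptable.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t2}]
The fourth moment case of Hua's lemma gives $\int|Ff_I|^2\ll P^{1+\eps}Y_I$. The points with $|f_I|^2\le P^\del Y_I$ therefore contribute $O(P^{1+\del+\eps}Y_I^2)$ to $\calJ(I)$. We dissect the rest of $\grA$ dyadically according to the size of $f_I$, and apply Lemmata \ref{red} and \ref{level}. This gives
$$\calJ(I)\ll\varpi_IY^7P^{1+\del+\eps}Y_I^2+\sum_{\emptyset\ne J\subseteq I}Y_J\calJ(I\setminus J).$$
Since $\varpi_{I\setminus J}\le Y_J\varpi_I$, induction on $|I|$ shows that $\calJ(I)\ll\varpi_IY^7P^{1+\del+\eps}Y_I^2$. In particular,
$$\calJ(I_0)\ll P^{3+\del+8/n}.$$
The weights in $F$ are positive, and are $\gg1$ for $1\le x\le P$. Theorem \ref{t2} therefore follows by orthogonality, on taking $\calB=\calD_{I_0}$ and $n>8/\eps$.

Finally, let $r(k)$ count the representations $k=x^3+y^3+z^3$ with $1\le x\le P$ and $y,z\in\calB$. Take $P$ to be a sufficiently small constant multiple of $X^{1/3}$, so that $r(k)=0$ for $k>X$. By Cauchy's inequality and Theorem \ref{t2},
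$$N(X)\ge\Bigl(\sum_kr(k)\Bigr)^2\Big/\sum_kr(k)^2\gg P^{3-\del-5\eps}.$$
As $1-\del/3=0.94808027\ldots$, this proves Theorem \ref{t1}.
\end{proof}

\end{document}
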